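\documentclass[11pt]{article}
\usepackage{amssymb}
\usepackage{amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\Eone}{\mathbb{E}_1}
\newcommand{\qed}{\hfill$\square$\bigskip}

\title{On the Polishability of subgroups\\ with a simple coset relation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\noindent{\it 2020 Mathematics Subject Classification.} Primary: 03E15, Secondary: 22A05, 54H05, 54H11\smallskip

\noindent{\it Keywords and phrases.} Polishable subgroup, coset relation, orbit equivalence relation, Borel reducibility, dichotomy\bigskip

\noindent{\bf Abstract.} We prove that a subgroup of a Polish group is Polishable exactly when its coset relation is Borel reducible to the orbit equivalence relation of a Polish group action. No algebraic assumption is made. We also prove that a Borel subgroup which is normal or solvable is either Polishable, or has a coset relation into which $\Eone$ embeds continuously. Both results extend a theorem of Solecki about abelian subgroups. They come from a Hurewicz-type test for Polishability, valid for every Borel subgroup.

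\section{Introduction}

This article concerns the descriptive set theory of Polish groups. Our terminology is that of [K] and [B-K]. Let $E$ and $F$ be equivalence relations on standard Borel spaces $X$ and $Y$. We write $E\leq_B F$, and call $E$ {\bf Borel reducible} to $F$, if some Borel map $f:X\rightarrow Y$ satisfies
$$x~E~x'\Leftrightarrow f(x)~F~f(x').$$
If the spaces are Polish and $f$ can be taken injective and continuous, then we write $E\sqsubseteq_c F$. By an {\bf orbit equivalence relation} we mean one induced by a Borel action of a Polish group on a standard Borel space. The basic obstruction to being reducible to such a relation is the relation on $(2^\omega)^\omega$ given by
$$\alpha~\Eone~\beta\Leftrightarrow\forall^\infty n\in\omega~~\alpha_n=\beta_n$$
(see [K-Lo]).

\begin{thm}\label{KL} (Kechris-Louveau) The relation $\Eone$ is not Borel reducible to any orbit equivalence relation.\end{thm}

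A subgroup $H$ of a Polish group $G$ has a {\bf coset relation}, defined on $G$ by
$$x~E^G_H~y\Leftrightarrow x^{-1}y\in H.$$
The subgroup is {\bf Polishable} if it has a Polish group topology finer than the one inherited from $G$. In this case $E^G_H$ is an orbit equivalence relation, for the action $h\cdot x:=xh^{-1}$. One would like to know whether, conversely, the complexity of the coset relation detects Polishability.\bigskip

\noindent{\bf Questions.} (1) Assume that $E^G_H$ is Borel reducible to an orbit equivalence relation. Is $H$ Polishable?\smallskip

\noindent(2) Assume that $H$ is Borel and $\Eone\not\leq_B E^G_H$. Is $H$ Polishable?\bigskip

Question (2) goes back to [K-Lo] (see also [So3]). By Theorem \ref{KL}, Question (1) is a weaker form of it. Solecki answered both positively for the ideals on $\omega$ in [So1], and then proved the following in [So3].

\begin{thm}\label{Sol} (Solecki) Let $H$ be an abelian Borel subgroup of a Polish group $G$. Then exactly one of the following holds:\smallskip

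(a) the group $H$ is Polishable,\smallskip

(b) $\Eone\sqsubseteq_c E^G_H$.\end{thm}

He obtained the same conclusion for the unions of increasing sequences of Polishable subgroups. As far as we know, both questions have remained open beyond these cases. For instance, the recent paper [Lu] quotes the characterization of Polishability by the coset relation for abelian subgroups only. Our main result settles Question (1).

\begin{thm}\label{main} Let $H$ be a subgroup of a Polish group $G$. The following are equivalent:\smallskip

(a) the group $H$ is Polishable,\smallskip

(b) the relation $E^G_H$ is Borel reducible to an orbit equivalence relation.\end{thm}

Countable Borel equivalence relations are orbit equivalence relations by the Feldman-Moore theorem, and so is the isomorphism of countable structures. This gives the following.

\begin{cor} Let $H$ be a subgroup of a Polish group $G$. Then $H$ is Polishable in each of the following cases:\smallskip

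(a) the relation $E^G_H$ is Borel reducible to the coset relation of a Polishable subgroup of some Polish group,\smallskip

(b) the relation $E^G_H$ is essentially countable or, more generally, classifiable by countable structures.\end{cor}

We settle Question (2) for two classes of subgroups. The first one covers all the quotient groups $G/H$ with $H$ Borel, and the second one contains Theorem \ref{Sol}.

\begin{thm}\label{dich} Let $H$ be a Borel subgroup of a Polish group $G$. Assume that $H$ is normal in $G$, or that $H$ is solvable. Then exactly one of the following holds:\smallskip

(a) the group $H$ is Polishable,\smallskip

(b) $\Eone\sqsubseteq_c E^G_H$.\end{thm}

\noindent{\bf Remarks.} (1) We do not settle Question (2) for arbitrary Borel subgroups. Proposition \ref{allH} isolates the case which is left.\smallskip

\noindent(2) Kechris and Louveau also asked whether every Borel equivalence relation $E$ with $\Eone\not\leq_B E$ is Borel reducible to an orbit equivalence relation. Theorem \ref{main} shows that Question (2) is precisely the restriction of this problem to coset relations.\bigskip

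Theorems \ref{main} and \ref{dich} are both derived from one test, for which we need some vocabulary.\bigskip

\noindent{\bf Notation.} Let $H$ be a Borel subgroup of a Polish group $G$. A {\bf hull} of $H$ is a Polishable subgroup $P$ of $G$, equipped with its Polish topology, which contains $H$ as a dense subgroup. The closure of $H$ in $G$ is an example. We set $\delta(A):=A^{-1}A$ if $A\subseteq G$. A set $S\subseteq G$ is\smallskip

- {\bf thick} if $H$ is the union of countably many sets $A$ with $\delta(A)\subseteq S$,\smallskip

- {\bf thin} if there is no $h\in H$ for which $h^{-1}S$ is thick.\smallskip

\noindent These two notions depend on $H$, but involve no topology.

\begin{thm}\label{test} Let $H$ be a Borel subgroup of a Polish group $G$. Then exactly one of the following holds:\smallskip

(a) the group $H$ is Polishable,\smallskip

(b) there is a hull $P$ of $H$ such that $H$ is covered by countably many thin closed subsets of $P$.\end{thm}

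Let us describe the arguments. They resemble those used by Lecomte in [L] to locate Borel equivalence relations in the Borel hierarchy. There, the Borel rank is absorbed by a transfinite sequence of finer and finer topologies, and a Cantor scheme of Mycielski type then avoids an increasing sequence of closed relations (see Theorem 3.2 in [L]). Theorem \ref{test} and Lemma \ref{scheme} are analogous to these two steps. The topologies in [L] come from [Lo] and from the representation theorem in [D-SR]. We need group topologies, so we build ours from the thick sets instead.

The approximation of a subgroup from outside by a transfinite sequence of Polishable subgroups is due to Saint Raymond [SR] and Solecki [So2] (see also [F-So]), and the use of closed covers to embed $\Eone$ follows the strategy of [So1] and [So3]. The limit argument in Section 4 is modelled on the proof of Theorem \ref{KL} given in [H]. What allows us to drop commutativity is the construction of a group topology in Lemma \ref{refine}, together with Lemma \ref{moves}.\bigskip

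Section 2 contains the elementary properties of the thick sets. We prove Theorem \ref{test} in Section 3, and our main result in Section 4. Section 5 provides a general way of embedding $\Eone$, which is applied in Section 6 to get Theorem \ref{dich}.

\section{Some facts about thick sets}

In Sections 2, 3 and 6, $H$ is a Borel subgroup of a Polish group $G$. We will use the following classical facts without further comment. A Polishable subgroup is Borel, and its Polish topology has the same Borel sets as its inherited topology (see 15.1 in [K]). A Borel homomorphism between Polish groups is continuous (see 9.10 in [K]). In particular, any inclusion between Polishable subgroups of $G$ is continuous, and $H$ is Borel in each of its hulls.

\begin{lem}\label{thick} (a) The thick sets form a filter, and they contain $1$. If $S$ is thick and $h\in H$, then $S\cap H$, $S^{-1}$ and $h^{-1}Sh$ are thick.\smallskip

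(b) Any neighborhood of $1$ in a Polishable subgroup containing $H$ is thick.\smallskip

(c) Let $S$ be thick, $Z$ be a nonempty Polish space, and $g:Z\rightarrow H$. Then there are a nonempty open set $U\subseteq Z$ and a dense subset $Q$ of $U$ with $\delta(g[Q])\subseteq S$. If $g$ is continuous and $S$ is closed, for the topology of some hull, then $\delta(g[U])\subseteq S$.\end{lem}

\noindent{\bf Proof.} (a) Two countable covers of $H$ have a countable common refinement. The set $\delta(A)$ is symmetric, and contains $1$ if $A\neq\emptyset$. Finally, if the sets $A_n$ cover $H$, then so do the sets $A_nh$, and $\delta(A_nh)=h^{-1}\delta(A_n)h$.\smallskip

\noindent(b) Choose an open neighborhood $V$ of $1$ such that $\delta(V)$ is inside the given neighborhood. Countably many sets $pV$ cover $H$, and $\delta(pV)=\delta(V)$.\smallskip

\noindent(c) Write $H=\bigcup_n A_n$ with $\delta(A_n)\subseteq S$. By Baire's theorem, some $g^{-1}(A_n)$ is dense in a nonempty open set $U$. We set $Q:=U\cap g^{-1}(A_n)$. The last assertion follows by continuity.\qed

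\noindent{\bf Notation.} Let $P$ be a hull of $H$. A set $A\subseteq P$ is {\bf narrow} in $P$ if the closure of $\delta(A)$ in $P$ is not thick.\bigskip

If $A$ is narrow, then so are its subsets, its closure, and the sets $aAb$ for $a,b\in H$. Moreover, {\it a narrow set is thin}. Indeed, if $h^{-1}A$ is thick, then $h\in A$, so that $h^{-1}A\subseteq\delta(A)$.

The next lemma is the usual kernel argument.

\begin{lem}\label{kernel} Let $P$ be a hull of $H$, and $\cal F$ be a family of subsets of $P$ closed under subsets. Assume that $H$ is not covered by countably many members of $\cal F$. Then there are a nonempty Polish space $Y$ and a continuous map $\pi:Y\rightarrow P$, with values in $H$, such that $\pi[U]\notin{\cal F}$ for each nonempty open set $U\subseteq Y$.\end{lem}

\noindent{\bf Proof.} Let $\rho:\omega^\omega\rightarrow P$ be continuous with range $H$. Let $O$ be the union of the basic open sets whose image is covered by countably many members of $\cal F$. The set $\rho[O]$ has such a cover, so that $Y:=\omega^\omega\setminus O$ is not empty. If $B$ is a basic open set and $\rho[B\cap Y]\in{\cal F}$, then $B\subseteq O$. Thus $\pi:=\rho_{\vert Y}$ is suitable.\qed

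\section{A test for Polishability}

\subsection{Refining a hull}

\begin{lem}\label{refine} Let $P$ be a hull of $H$. Assume that $H$ is not covered by countably many sets narrow in $P$. Then there is a hull $P'\subseteq P$ of $H$ such that, for each closed subset $F$ of $P$,\smallskip

(a) the set $F$ is thick exactly when $F\cap P'$ is a neighborhood of $1$ in $P'$,\smallskip

(b) the set $F$ is thin exactly when $F\cap P'$ is nowhere dense in $P'$.\end{lem}

\noindent{\bf Proof.} Closures are taken in $P$. We apply Lemma \ref{kernel} to the family of narrow sets, which gives $\pi:Y\rightarrow H$. Let $\cal U$ be a countable basis of $Y$ made of nonempty sets. For $U\in{\cal U}$, the set
$$L_U:=\overline{\delta(\pi[U])}$$
is thick. By Lemma \ref{thick}.(c), any closed thick set contains some $L_U$. So the family $\cal L$ of the closed thick subsets of $P$ has a countable basis.\bigskip

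\noindent{\bf Claim.} {\it For each $F\in{\cal L}$, there is $C\in{\cal L}$ with $CC\subseteq F$.}\bigskip

We apply Lemma \ref{thick}.(c) to the map $(y,y')\mapsto\pi(y)\pi(y')$. This gives $U_0,U_1\in{\cal U}$ such that $b^{-1}a^{-1}a'b'\in F$ for all $a,a'\in\pi[U_0]$ and $b,b'\in\pi[U_1]$. As $F$ is closed,
$$b^{-1}L_{U_0}b'\subseteq F\mbox{ for all }b,b'\in\pi[U_1].$$
If $y\in U_1$, then $\pi(y)^{-1}L_{U_0}\pi(y)$ is in $\cal L$, and therefore contains some $L_U$. In other words, $U_1$ is the union of the countably many relatively closed sets
$$\{y\in U_1\mid\pi(y)L_U\pi(y)^{-1}\subseteq L_{U_0}\},\qquad U\in{\cal U}.$$
By Baire's theorem, one of them, with index $U$ say, contains some $U_2\in{\cal U}$. If $c\in L_U$ and $b,b'\in\pi[U_2]$, then
$$c\,b^{-1}b'=b^{-1}(bcb^{-1})b'\in b^{-1}L_{U_0}b'\subseteq F.$$
Thus $L_UL_{U_2}\subseteq F$, and we can set $C:=L_U\cap L_{U_2}$.\hfill$\diamond$\bigskip

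By the claim and Lemma \ref{thick}.(a), the sets $F\cap H$, for $F\in{\cal L}$, form a basis of neighborhoods of $1$ for a group topology $\sigma$ on $H$. By Lemma \ref{thick}.(b), $\sigma$ is finer than the topology induced by $P$. It is Hausdorff and first countable, and hence metrizable (see 9.1 in [K]).

It is also separable. Indeed, for each $U\in{\cal U}$, we write $H$ as a countable union of nonempty sets $A$ with $\delta(A)\subseteq L_U$, and we pick a point in each of these sets. Each set $hL_U$, with $h\in H$, contains one of the chosen points.

The completion $P'$ of $(H,\sigma)$ for the two-sided uniformity is therefore a Polish group in which $H$ is dense (see Chapter 1 in [B-K]). The inclusion of $H$ into $P$ extends to a continuous homomorphism $j:P'\rightarrow P$.

Let us check that $j$ is injective. Assume that $j(p)=1$, and let $(h_n)$ be a sequence in $H$ converging to $p$ in $P'$. It converges to $1$ in $P$. If $F\in{\cal L}$, then $h_n^{-1}h_m\in F$ for all large $n$ and $m$. We let $m$ go to infinity. As $F$ is closed in $P$, we get $h_n^{-1}\in F$ for all large $n$. So $(h_n)$ converges to $1$ for $\sigma$, and $p=1$. We identify $P'$ with its image, which is a hull of $H$.\smallskip

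(a) If $F$ is thick, then $F\cap P'$ is closed in $P'$ and contains a neighborhood of $1$ in the dense subgroup $H$. So it is a neighborhood of $1$ in $P'$. The converse is Lemma \ref{thick}.(b).\smallskip

(b) By (a), the points $h\in H$ for which $h^{-1}F$ is thick are the points of $H$ in the interior of $F\cap P'$ in $P'$. It remains to use the density of $H$ in $P'$.\qed

\subsection{Proof of Theorem \ref{test}}

Assume that (a) holds, and that $H$ is covered by closed subsets $F_n$ of a hull. The sets $F_n\cap H$ are closed for the Polish topology of $H$, so one of them has an interior point $h$. By Lemma \ref{thick}.(b), $h^{-1}F_n$ is thick. Thus (b) fails.\bigskip

Assume now that (b) fails. Narrow sets have thin closures, so Lemma \ref{refine} applies to every hull. We define a decreasing sequence $(P_\xi)_{\xi<\omega_1}$ of hulls. Let $P_0$ be the closure of $H$ in $G$, and $P_{\xi+1}:=P'_\xi$. If $\lambda$ is a limit ordinal, then $\bigcap_{\xi<\lambda}P_\xi$ is Polishable, since it can be identified with a closed subgroup of $\prod_{\xi<\lambda}P_\xi$. We let $P_\lambda$ be the closure of $H$ in this Polish group.

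We say that $B\subseteq G$ is {\bf regular at} $\xi$ if there are an open subset $O$ of $P_\xi$ and thin closed subsets $F_n$ of $P_\xi$ such that
$$(B\cap P_\xi)\,\triangle\,O\subseteq\bigcup_{n\in\omega}F_n.$$
In this case $B$ is regular at each $\eta\geq\xi$, as we see by intersecting all these sets with $P_\eta$.\bigskip

\noindent{\bf Claim.} {\it Any Borel subset of $G$ is regular at some countable ordinal.}\bigskip

Open sets are regular at $0$. Countably many sets which are regular somewhere are regular at a common ordinal, and so is their union.

It remains to pass to complements. Let $B$ be regular at $\xi$, with witnesses $O$ and $(F_n)$. We set $F:=P_\xi\setminus O$. Let $O'$ be the interior of $F\cap P_{\xi+1}$ in $P_{\xi+1}$, and
$$N:=(F\cap P_{\xi+1})\setminus O'.$$
The set $N$ is closed in $P_{\xi+1}$. Assume that $h\in H$ and $h^{-1}N$ is thick. Then $h\in N$. On the other hand, $h^{-1}F$ is thick and closed in $P_\xi$, so that $h\in O'$ by Lemma \ref{refine}.(a). This is absurd, and hence $N$ is thin. Now $O'$, $N$ and the sets $F_n\cap P_{\xi+1}$ witness that $G\setminus B$ is regular at $\xi+1$.\hfill$\diamond$\bigskip

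In particular, $H$ is regular at some $\xi$, with witnesses $O$ and $(F_n)$. As (b) fails, the sets $F_n$ do not cover $H$, so that $O$ meets $H$. Thus $O\cap P_{\xi+1}$ is a nonempty open subset of $P_{\xi+1}$. It is contained in $H\cup\bigcup_nF_n$, and each $F_n\cap P_{\xi+1}$ is nowhere dense in $P_{\xi+1}$ by Lemma \ref{refine}.(b).

So the Borel subgroup $H$ is not meager in $P_{\xi+1}$. By Pettis' theorem, it is clopen in $P_{\xi+1}$ (see 9.9 and 9.11 in [K]). As it is dense, $H=P_{\xi+1}$, and (a) holds.\qed

\section{Coset relations reducible to an orbit equivalence relation}

We saw in the introduction that (a) implies (b) in Theorem \ref{main}. In this section, we assume (b). So we have a Borel action of a Polish group $K$ on a standard Borel space $X$, and a Borel map $\theta:G\rightarrow X$ with
$$x^{-1}y\in H\Leftrightarrow\theta(y)\in K\cdot\theta(x).$$
By Theorem 5.2.1 in [B-K], we may assume that $X$ is Polish and the action is continuous. Orbits are Borel (see 15.14 in [K]), so that $H=\theta^{-1}\big(K\cdot\theta(1)\big)$ is Borel.

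We fix a hull $P$ of $H$. From now on, the topological notions about subsets of $P$ refer to the Polish topology of $P$. The restriction of $\theta$ to $P$ is Borel. If $h\in H$ and $W\subseteq K$ is open, then the set
$$M(h,W):=\{u\in P\mid\theta(uh)\in W\cdot\theta(u)\}$$
is analytic, and thus has the Baire property. Note that $M(h,K)=P$.

\begin{lem}\label{moves} Let $O$ be a nonempty open subset of $P$, and $V$ be an open neighborhood of $1$ in $K$. Then the set
$$S:=\{h\in H\mid O\cap M(h,V)\mbox{ is not meager}\}$$
is thick.\end{lem}

\noindent{\bf Proof.} Choose an open neighborhood $V'$ of $1$ in $K$ with $V'V'^{-1}\subseteq V$, and a sequence $(\gamma_i)$ with $K=\bigcup_iV'\gamma_i$. For $i\in\omega$ and a nonempty set $B$ from a fixed countable basis of $P$, we set
$$A_{B,i}:=\{k\in H\mid Bk\subseteq O\mbox{ and }M(k,V'\gamma_i)\mbox{ is comeager in }B\}.$$
If $k\in H$, then the sets $M(k,V'\gamma_i)$ cover $P$, so one of them is comeager in some basic open subset of $Ok^{-1}$. Thus $H$ is the union of the sets $A_{B,i}$.

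Let $k,k'\in A_{B,i}$. For comeager many $g\in B$, both $\theta(gk)$ and $\theta(gk')$ are in $V'\gamma_i\cdot\theta(g)$. For such a $g$, we have $\theta(gk')\in V\cdot\theta(gk)$, which means that $gk\in M(k^{-1}k',V)$. So $M(k^{-1}k',V)$ is comeager in the nonempty open subset $Bk$ of $O$. This shows that $\delta(A_{B,i})\subseteq S$.\qed

\noindent{\bf Proof of Theorem \ref{main}.} Let $(F_n)$ be a sequence of thin closed subsets of $P$. We will find $w\in H$ outside $\bigcup_nF_n$. As $P$ is an arbitrary hull, Theorem \ref{test} will then show that $H$ is Polishable.

There are dense open subsets $O_n$ of $P$ such that the restriction of $\theta$ to $\Omega:=\bigcap_nO_n$ is continuous (see 8.38 in [K]). We fix complete compatible metrics on $P$ and $K$. We construct nonempty open sets $U_n,N_n\subseteq P$ and $W_n\subseteq K$, as well as points $w_n$, satisfying the following conditions.
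$$\begin{array}{ll}
(1) & \overline{U_{n+1}}\subseteq U_n,\quad\overline{N_{n+1}}\subseteq N_n,\quad\overline{W_{n+1}}\subseteq W_n\cr
(2) & U_{n+1},N_{n+1},W_{n+1}\mbox{ have diameter at most }2^{-n}\cr
(3) & w_n\in N_n\cap H\cr
(4) & N_{n+1}\cap F_n=\emptyset\cr
(5) & U_{n+1}\subseteq O_n,\quad U_{n+1}N_{n+1}\subseteq O_n\cr
(6) & M(w_n,W_n)\mbox{ is comeager in }U_n
\end{array}$$
Suppose that these objects are given. By (1) and (2), the three sequences of open sets shrink to points $u$, $w$ and $\gamma$ respectively. By (4), $w\notin\bigcup_nF_n$. By (5), $u$ and $uw$ are in $\Omega$. By (6), we can choose
$$u_n\in U_n\cap\Omega\cap\Omega w_n^{-1}$$
and $\gamma_n\in W_n$ with $\theta(u_nw_n)=\gamma_n\cdot\theta(u_n)$. The sequences $(u_n)$ and $(u_nw_n)$ converge, inside $\Omega$, to $u$ and $uw$. Moreover, $(\gamma_n)$ converges to $\gamma$. Hence $\theta(uw)=\gamma\cdot\theta(u)$, and $w\in H$ as desired.\bigskip

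We now carry out the construction. We start with $U_0:=N_0:=P$, $W_0:=K$ and $w_0:=1$. Assume that stage $n$ is completed.

The set $W_n$ is a countable union of open sets $W$ with the following property: for some open neighborhood $V$ of $1$ in $K$, the set $VW$ has diameter at most $2^{-n}$ and its closure is contained in $W_n$. By (6), there are such $W$ and $V$, and a nonempty open set $U\subseteq U_n$, for which $M(w_n,W)$ is comeager in $U$. We set $W_{n+1}:=VW$.

We apply Lemma \ref{moves} to $O:=Uw_n$ and $V$, which gives a thick set $S$. By Lemma \ref{thick}, $S\cap w_n^{-1}N_n$ is thick. As $F_n$ is thin, this set is not contained in $w_n^{-1}F_n$. So there is $h\in S$ such that
$$w_{n+1}:=w_nh\in N_n\setminus F_n.$$
For non-meager many $v\in U$, we have both $vw_n\in M(h,V)$ and $v\in M(w_n,W)$, and then
$$\theta(vw_{n+1})\in V\cdot\theta(vw_n)\subseteq VW\cdot\theta(v).$$
Thus $M(w_{n+1},W_{n+1})$ is comeager in a nonempty open set $U'\subseteq U$. We pick a point $v$ in $U'\cap O_n\cap O_nw_{n+1}^{-1}$. Conditions (1)-(6) hold if $U_{n+1}\subseteq U'$ and $N_{n+1}$ are sufficiently small open neighborhoods of $v$ and $w_{n+1}$.\qed

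\section{Embedding $\Eone$ and avoiding countably many closed sets}

The next lemma is a variant of Mycielski's theorem for infinite products.

\begin{lem}\label{scheme} Let $P$ be a Polish group, and $(F_n)$ be an increasing sequence of closed subsets of $P$ with $1\in F_0$. Let $Y_n$ be Polish spaces, $e_n\in Y_n$, and $\phi_m:Y_0\times\cdots\times Y_m\rightarrow P$ be continuous maps with $\phi_{m+1}(y,e_{m+1})=\phi_m(y)$. We assume the following.\smallskip

$(\ast)$ Let $n\leq m$, $A$ be a nonempty open subset of $Y_n$, and $R_i$ be a finite subset of $Y_i$ for each $i\leq m$ different from $n$. Then there are $a,a'\in A$ such that $\phi_m(x)^{-1}\phi_m(y)\notin F_n$ whenever $\{x_n,y_n\}=\{a,a'\}$, $x_i,y_i\in R_i$ for $i\neq n$, and $x_i=y_i$ for $i>n$.\smallskip

\noindent Then there are maps $c_n:2^\omega\rightarrow Y_n$ such that
$$f(\alpha):=\lim_{m\rightarrow\infty}\phi_m\big(c_0(\alpha_0),\ldots,c_m(\alpha_m)\big)$$
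defines an injective continuous map $f:(2^\omega)^\omega\rightarrow P$, and $f(\alpha)^{-1}f(\beta)\notin\bigcup_nF_n$ if $(\alpha,\beta)\notin\Eone$.\end{lem}

\noindent{\bf Proof.} We fix complete compatible metrics. Let $(n_m,r_m)_{m\in\omega}$ be an injective enumeration of $\omega\times2^{<\omega}$ along which $n_m+\vert r_m\vert$ does not decrease. Note that $n_m\leq m$. For $i\leq m$, let $T^m_i$ be the finite tree made of $\emptyset$ and of the sequences $r_l0,r_l1$ with $l<m$ and $n_l=i$. In order to go from stage $m$ to stage $m+1$, we split the leaf $r_m$ of $T^m_{n_m}$ and we add the tree $T^{m+1}_{m+1}=\{\emptyset\}$.

An $m$-{\bf cell} is a sequence $\vec s=(s_i)_{i\leq m}$, where $s_i$ is a leaf of $T^m_i$. We construct a nonempty open set $U^m_{i,s}\subseteq Y_i$ for each leaf $s$ of $T^m_i$, and an open set $O^m_{\vec s}\subseteq P$ for each $m$-cell $\vec s$, satisfying the following conditions.
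$$\begin{array}{ll}
(1) & \overline{U^{m+1}_{i,t}}\subseteq U^m_{i,s}\mbox{ if }s\subseteq t\cr\cr
(2) & \overline{O^{m+1}_{\vec t}}\subseteq O^m_{\vec s}\mbox{ if }s_i\subseteq t_i\mbox{ for each }i\leq m\cr\cr
(3) & U^{m+1}_{i,t},O^{m+1}_{\vec t}\mbox{ have diameter at most }2^{-m}\cr\cr
(4) & \phi_m\big[\prod_{i\leq m}U^m_{i,s_i}\big]\subseteq O^m_{\vec s}\cr\cr
(5) & (O^{m+1}_{\vec t})^{-1}O^{m+1}_{\vec u}\cap F_{n_m}=\emptyset\cr
& \mbox{if }\{t_{n_m},u_{n_m}\}=\{r_m0,r_m1\}\mbox{ and }t_i=u_i\mbox{ for each }i>n_m
\end{array}$$
Suppose that these objects are given. Let $c_i(\alpha_i)$ be the point common to the sets $U^m_{i,s}$ with $s\subseteq\alpha_i$. Each $\alpha\in(2^\omega)^\omega$ extends exactly one $m$-cell, and we let $f(\alpha)$ be the point common to the corresponding sets $O^m_{\vec s}$. The map $f$ is continuous by (3), and it is the required limit by (4).

Assume that $\alpha_n\neq\beta_n$ for some $n\geq N$. Let $m$ be minimal such that $n_m\geq N$ and one of $\alpha_{n_m},\beta_{n_m}$ extends $r_m0$ while the other one extends $r_m1$. If $n_m<i\leq m+1$, then $\alpha_i$ and $\beta_i$ extend the same leaf of $T^{m+1}_i$, by minimality. By (5), $f(\alpha)^{-1}f(\beta)$ is not in $F_{n_m}$, and hence not in $F_N$. With $N=0$, this shows that $f$ is injective. If $(\alpha,\beta)\notin\Eone$, then this applies to every $N$.\bigskip

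We start the construction with $U^0_{0,\emptyset}:=Y_0$ and $O^0_{(\emptyset)}:=P$. Assume that stage $m$ is completed. We attach a point of $U^m_{i,s}$ to each leaf $s$ of $T^m_i$, except when $(i,s)=(n_m,r_m)$. We apply $(\ast)$ to $n_m$, $m$, $A:=U^m_{n_m,r_m}$ and the finite sets $R_i$ of the points just chosen in $Y_i$. We attach the resulting points $a,a'$ to $r_m0,r_m1$, and $e_{m+1}$ to the leaf of $T^{m+1}_{m+1}$.

Each $(m+1)$-cell $\vec t$ now determines a sequence of points. Let $p_{\vec t}$ be its image by $\phi_{m+1}$, which is also the image by $\phi_m$ of its first $m+1$ terms. We have $p_{\vec t}\in O^m_{\vec s}$ in the situation of (2), and $p_{\vec t}^{-1}p_{\vec u}\notin F_{n_m}$ in the situation of (5). We first choose small open neighborhoods $O^{m+1}_{\vec t}$ of the points $p_{\vec t}$, and then small open neighborhoods $U^{m+1}_{i,t}$ of the attached points.\qed

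\section{Normal subgroups and solvable subgroups}

By Theorem \ref{KL}, (a) and (b) are incompatible in Theorem \ref{dich}. So we have to embed $\Eone$ when $H$ is not Polishable.

\subsection{Arbitrary Borel subgroups}

\begin{prop}\label{allH} Let $H$ be a Borel subgroup of a Polish group $G$ which is not Polishable. Then one of the following holds:\smallskip

(a) $\Eone\sqsubseteq_c E^G_H$,\smallskip

(b) there is a hull $P$ of $H$ such that $H$ is covered by countably many closed sets narrow in $P$.\end{prop}

\noindent{\bf Proof.} Assume that (b) fails. Theorem \ref{test} gives a hull $P$ and thin closed subsets $F_n$ of $P$ covering $H$. Lemma \ref{refine} applies to $P$ and gives $P'$. By part (b) of this lemma, a finite union of thin closed sets is thin. So we may assume that $(F_n)$ is increasing and $1\in F_0$.

Lemma \ref{kernel}, applied to the narrow sets, gives $\pi:Y\rightarrow H$. Multiplying $\pi$ on the left by a constant, we may assume that $\pi(e)=1$ for some $e\in Y$. We set $Y_n:=Y$, $e_n:=e$ and
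$$\phi_m(y_0,\ldots,y_m):=\pi(y_m)\cdots\pi(y_0).$$
Let us check $(\ast)$. If $x$ and $y$ are as in $(\ast)$, then
$$\phi_m(x)^{-1}\phi_m(y)=z^{-1}\pi(x_n)^{-1}\pi(y_n)z',$$
where $z,z'$ belong to a finite set $T\subseteq H$ depending only on the sets $R_i$. We set $C:=\bigcup_{z,z'\in T}zF_nz'^{-1}$. The set $C\cup C^{-1}$ is closed in $P$, and its trace on $P'$ is nowhere dense in $P'$. So it is not thick. As $\pi[A]$ is not narrow, there are $a,a'\in A$ with $\pi(a)^{-1}\pi(a')\notin C\cup C^{-1}$. This proves $(\ast)$.

Let $f$ be given by Lemma \ref{scheme}. If $(\alpha,\beta)\notin\Eone$, then $f(\alpha)^{-1}f(\beta)\notin H$. If $(\alpha,\beta)\in\Eone$, then
$$\phi_m\big(c_0(\alpha_0),\ldots,c_m(\alpha_m)\big)^{-1}\phi_m\big(c_0(\beta_0),\ldots,c_m(\beta_m)\big)$$
is eventually equal to a fixed element of $H$, so that $f(\alpha)^{-1}f(\beta)\in H$. As $f$ is also continuous as a map into $G$, (a) holds.\qed

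In case (b) of Proposition \ref{allH}, we will use the following construction.\bigskip

\noindent{\bf Notation.} Let $P$ be a hull of $H$. Assume that we are given closed sets $D_i\subseteq P$ covering $H$, with $1\in D_0$, and narrow sets $C_i\subseteq P$. We set
$$F_n:=\bigcup_{i\leq n}D_i,\qquad L_i:=\overline{\delta(C_i)}.$$
As $L_i$ is not thick, Lemma \ref{kernel} applies to the family of the sets $A$ with $\delta(A)\subseteq L_i$. For $i\leq n$, this gives a nonempty Polish space $Z_{n,i}$ and a map $\rho_{n,i}:Z_{n,i}\rightarrow H$, continuous into $P$, such that
\begin{equation}\label{avoid}
\delta(\rho_{n,i}[U])\not\subseteq L_i\mbox{ for each nonempty open set }U\subseteq Z_{n,i}.
\end{equation}
This property is kept if we multiply $\rho_{n,i}$ on the left by an element of $H$, or restrict it to a nonempty open set. So we can ensure that $\rho_{n,i}$ takes the value $1$, and that its range is inside a prescribed neighborhood of $1$ in $P$. We set $Y_n:=\prod_{i\leq n}Z_{n,i}$ and
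$$\pi_n(z_0,\ldots,z_n):=\rho_{n,0}(z_0)\cdots\rho_{n,n}(z_n),$$
and we choose $e_n\in Y_n$ with $\pi_n(e_n)=1$. We will take for $\phi_m(y)$ either the {\bf increasing product} $\pi_0(y_0)\cdots\pi_m(y_m)$, or the {\bf decreasing product} $\pi_m(y_m)\cdots\pi_0(y_0)$. In both cases, $\phi_m$ is a product of factors $\rho_{n,i}$.

\begin{lem}\label{fail} Assume that $(\ast)$ fails for these objects. Then there are $i\leq n\leq m$, a nonempty open set $U\subseteq Z_{n,i}$, and $t\in H$ such that
$$t^{-1}\delta(\rho_{n,i}[U])\,t\subseteq\delta(D_i).$$
Moreover, $t$ is a value of the product of the factors located on the right of $\rho_{n,i}$ in $\phi_m$.\end{lem}

\noindent{\bf Proof.} Let $n,m,A$ and the sets $R_j$ witness the failure of $(\ast)$. Then $A^2$ is covered by finitely many closed sets, each of them being
$$\{(x_n,y_n)\in Y_n^2\mid\phi_m(x)^{-1}\phi_m(y)\in D_i\}$$
or its image by the exchange of coordinates, for some $i\leq n$ and some fixed values of the other coordinates of $x$ and $y$. So one of the displayed sets has a nonempty interior. We fix a point of this interior, and we let only the coordinate $z\in Z_{n,i}$ of $y_n$ vary, in a small open set $U$. Then $\phi_m(x)^{-1}\phi_m(y)$ has the form $p\,\rho_{n,i}(z)\,t$, where $p$ and $t$ are fixed and $t$ is as described. Thus $p\,\rho_{n,i}[U]\,t\subseteq D_i$, and it remains to apply $\delta$.\qed

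\subsection{Normal subgroups}

\noindent{\bf Proof of Theorem \ref{dich} when $H$ is normal.} By Proposition \ref{allH}, we may assume that $H$ is covered by narrow closed subsets $C^0_j$ of a hull $P$.

Let $h\in H$. As $H$ is normal, the closed sets $\{g\in P\mid ghg^{-1}\in C^0_j\}$ cover $P$. By Baire's theorem, one of them contains a set $dV$, where $d$ is in a fixed countable subset of $H$ dense in $P$, and $V$ is in a fixed countable basis of neighborhoods of $1$ in $P$. This means that $vhv^{-1}\in d^{-1}C^0_jd$ for each $v\in V$.

We enumerate the pairs $(d^{-1}C^0_jd,V)$ as $(C_i,V_i)_{i\in\omega}$. The sets $C_i$ are narrow and closed, and the closed sets
$$D_i:=\{p\in P\mid\forall v\in V_i~~vpv^{-1}\in C_i\}$$
cover $H$. We may assume that $1\in D_0$.

We use the increasing products. Let us list the pairs $(n,i)$ with $i\leq n$ in the lexicographical order, which is the order of the factors. We choose neighborhoods $W_r$ of $1$ in $P$ such that $W_{r+1}W_{r+1}\subseteq W_r$, and $W_r\subseteq V_i$ if $(n,i)$ is the $r$th pair. We ensure that the $r$th factor takes its values in $W_r$. Note that $W_{r+1}W_{r+2}\cdots W_s\subseteq W_r$ if $s>r$.

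Assume that $(\ast)$ fails. The element $t$ given by Lemma \ref{fail} is then in $V_i$, so that
$$\delta(\rho_{n,i}[U])\subseteq\delta(tD_it^{-1})\subseteq\delta(C_i)\subseteq L_i.$$
This contradicts (\ref{avoid}). So Lemma \ref{scheme} applies and gives $f$.

If $(\alpha,\beta)\notin\Eone$, then $f(\alpha)^{-1}f(\beta)\notin H$. If $(\alpha,\beta)\in\Eone$, then
$$\phi_m\big(c_0(\beta_0),\ldots,c_m(\beta_m)\big)\phi_m\big(c_0(\alpha_0),\ldots,c_m(\alpha_m)\big)^{-1}$$
is eventually equal to a fixed element of $H$. Thus $f(\beta)f(\alpha)^{-1}$ is in $H$, and so is its conjugate $f(\alpha)^{-1}f(\beta)$. Therefore $\Eone\sqsubseteq_cE^G_H$.\qed

\subsection{Solvable subgroups}

\begin{lem}\label{comm} Let $N$ be a Polishable subgroup of $G$ with $[H,H]\subseteq N\subseteq H$. Let $V$ be a neighborhood of $1$ for the Polish topology of $N$, and $t\in H$. Then the set
$$\{c\in H\mid t^{-1}c^{-1}tc\in V\}$$
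is thick.\end{lem}

\noindent{\bf Proof.} The subgroup $N$ is normal in $H$. The conjugation by an element of $H$ is a Borel automorphism of $N$, and hence a homeomorphism of $N$. We set $b(k):=ktk^{-1}t^{-1}\in N$ for $k\in H$. If $B$ belongs to a fixed countable basis of $N$, then we set
$$A_B:=\{k\in H\mid b(k)\in B\mbox{ and }BB^{-1}\subseteq(kt)V(kt)^{-1}\}.$$
These sets cover $H$, since $(kt)V(kt)^{-1}$ is a neighborhood of $1$ in $N$ for each $k\in H$.

Let $k,k'\in A_B$, and $c:=k^{-1}k'$. As $ktk^{-1}=b(k)b(k')^{-1}k'tk'^{-1}$, we get
$$t^{-1}c^{-1}tc=t^{-1}k'^{-1}(ktk^{-1})k'=(k't)^{-1}b(k)b(k')^{-1}(k't)\in V.$$
So $\delta(A_B)$ is contained in the set under consideration.\qed

\noindent{\bf Proof of Theorem \ref{dich} when $H$ is solvable.} We argue by induction on the derived length of $H$, for all Polish groups $G$ at once. The trivial group is Polishable.

Let $H$ be nontrivial, $G_1$ be the closure of $[H,H]$ in $G$, and $N:=H\cap G_1$. The group $G_1$ has the same derived length as $[H,H]$, so that the derived length of $N$ is smaller than that of $H$. Moreover, $E^{G_1}_N$ is the restriction of $E^G_H$ to $G_1$. If $N$ is not Polishable, then the induction assumption gives $\Eone\sqsubseteq_cE^G_H$.

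So we may assume that $N$ is Polishable and $H$ is not. By Proposition \ref{allH}, we may also assume that $H$ is covered by narrow closed subsets $C^0_j$ of a hull $P$.

Let $h\in H$. The sets $\{g\in N\mid hg\in C^0_j\}$ are closed for the Polish topology of $N$, and they cover $N$. By Baire's theorem, one of them contains a set $Vd$, where $d$ is in a fixed countable dense subset of $N$, and $V$ is in a fixed countable basis of neighborhoods of $1$ in $N$.

We enumerate the pairs $(C^0_jd^{-1},V)$ as $(C_i,V_i)_{i\in\omega}$. The sets $C_i$ are narrow and closed in $P$, and the closed sets
$$D_i:=\{p\in P\mid pV_i\subseteq C_i\}$$
cover $H$. We may assume that $1\in D_0$. As $D_i\subseteq D_iV_i\subseteq C_i$, we have $\delta(D_i)V_i\subseteq L_i$.

This time, we use the decreasing products. Assume that $(\ast)$ fails, and let $i,n,U,t$ be given by Lemma \ref{fail}. By Lemmas \ref{comm} and \ref{thick}.(c), there are a nonempty open set $U'\subseteq U$ and a dense subset $Q$ of $U'$ such that $t^{-1}c^{-1}tc\in V_i$ for each $c\in\delta(\rho_{n,i}[Q])$. For such a $c$,
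$$c=(t^{-1}ct)(t^{-1}c^{-1}tc)\in\delta(D_i)V_i\subseteq L_i.$$
As $L_i$ is closed, $\delta(\rho_{n,i}[U'])\subseteq L_i$, which contradicts (\ref{avoid}).

So Lemma \ref{scheme} applies and gives $f$. As the products are decreasing, the end of the proof of Proposition \ref{allH} shows that $f$ reduces $\Eone$ to $E^G_H$.\qed

\noindent{\bf Remark.} In the proof of Theorem \ref{dich}, the assumptions on $H$ serve to deal with the conjugation by $t$ in Lemma \ref{fail}. We do not know how to do this for an arbitrary Borel subgroup. The proof of Theorem \ref{main} does not meet this difficulty, because there each factor $h$ is chosen when the previous product $w_n$ is already known.

\section{References}

\noindent [B-K]\ \ H. Becker and A. S. Kechris, {\it The descriptive set theory of Polish group actions,} London Math. Soc. Lecture Note Ser. 232, Cambridge University Press, 1996\smallskip

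\noindent [D-SR]\ \ G. Debs and J. Saint Raymond, Borel liftings of Borel sets: some decidable and undecidable statements, {\it Mem. Amer. Math. Soc.} 187, 876 (2007)\smallskip

\noindent [F-So]\ \ I. Farah and S. Solecki, Borel subgroups of Polish groups, {\it Adv. Math.} 199 (2006), 499-541\smallskip

\noindent [H]\ \ G. Hjorth, {\it Classification and orbit equivalence relations,} Math. Surveys Monogr. 75, Amer. Math. Soc., 2000\smallskip

\noindent [K]\ \ A. S. Kechris, {\it Classical Descriptive Set Theory,} Springer-Verlag, 1995\smallskip

\noindent [K-Lo]\ \ A. S. Kechris and A. Louveau, The classification of hypersmooth Borel equivalence relations, {\it J. Amer. Math. Soc.} 10 (1997), 215-242\smallskip

\noindent [L]\ \ D. Lecomte, On the complexity of Borel equivalence relations with some countability property, arXiv preprint, 2018\smallskip

\noindent [Lo]\ \ A. Louveau, A separation theorem for $\Sigma^1_1$ sets, {\it Trans. Amer. Math. Soc.} 260 (1980), 363-378\smallskip

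\noindent [Lu]\ \ M. Lupini, Complexity classes of Polish subgroups, arXiv:2202.01965, version of November 2026\smallskip

\noindent [SR]\ \ J. Saint Raymond, Espaces \`a mod\`ele s\'eparable, {\it Ann. Inst. Fourier} 26 (1976), 211-256\smallskip

\noindent [So1]\ \ S. Solecki, Analytic ideals and their applications, {\it Ann. Pure Appl. Logic} 99 (1999), 51-72\smallskip

\noindent [So2]\ \ S. Solecki, Polish group topologies, in {\it Sets and proofs,} London Math. Soc. Lecture Note Ser. 258, Cambridge University Press, 1999, 339-364\smallskip

\noindent [So3]\ \ S. Solecki, The coset equivalence relation and topologies on subgroups, {\it Amer. J. Math.} 131 (2009), 571-605

\end{document}
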